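# Hypersurfaces with prescribed singularities and Shustin's conjecture on the analytic order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shustin's conjecture that an isolated critical point in $n$ variables with Milnor number $\mu$ is right equivalent to a polynomial of degree at most $a_n\mu^{1/n}$. We also give an existence theorem for divisors with arbitrary prescribed isolated singularities on any smooth projective variety. For $A_k$-singularities its leading term is optimal, even when $k$ grows with the degree. The method for this optimal bound develops Galati and Knutsen's deformation of tacnodes.

## 1. Introduction

We work over $\mathbb C$, with $n\ge2$. Let $\mathcal O=\mathbb C\{z_1,\dots,z_n\}$, with maximal ideal $\mathfrak m$. A *singularity* is a germ $f\in\mathfrak m^2$ with an isolated critical point. Let $J(f)$ be its Jacobian ideal, and put
$$\mu(f)=\dim\mathcal O/J(f),\qquad \tau(f)=\dim\mathcal O/((f)+J(f))\le\mu(f).$$
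Two germs are *right equivalent* if they differ by a change of coordinates. They have the same *type* if they differ by a change of coordinates and a unit. The *analytic order* $d(f)$ is the least degree of a polynomial right equivalent to $f$. The type $A_k$ is that of $z_1^{k+1}+z_2^2+\dots+z_n^2$.

Let $V$ be a space of sections of a line bundle, and let $q_1,\dots,q_a$ be isolated singular points of the zero set of $F\in V$. The ideals $(F)+J(F)$ at these points define their *Tjurina scheme* $T$. We call $V$ *versal* at these points if $V\to\mathcal O_T$ is onto. A divisor with isolated singularities is *T-smooth* if its complete linear system is versal at the set of all its singular points. The divisors with the same singularity types then form, near it, a smooth family of the expected codimension $\sum\tau$.

### Previous results

Bézout's theorem and finite determinacy give the classical bounds
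$$\mu(f)^{1/n}+1\le d(f)\le\mu(f)+1.$$
Shustin [S] proved $d(f)<4\sqrt{\mu(f)}-1$ for $n=2$. He conjectured that $d(f)\le a_n\mu(f)^{1/n}$ in every dimension, and proved this for $A_k$.

The global problem asks which collections of singularities occur on a hypersurface of degree $d$ in $\mathbb P^n$. A necessary condition is $\sum\mu\le(d-1)^n$. A sufficient condition of the same order is called *asymptotically proper*.

* For plane curves, such a condition was found by Greuel, Lossen and Shustin [GLS1] for topological types. Shustin [S] proved that $\sum\mu\le(d^2-2d+3)/9$ suffices for analytic types. Other surfaces are treated in [KT] and [S].
* For $n\ge3$, Shustin and Westenberger [SW] treated singularities of corank at most two and quasihomogeneous singularities. For a fixed finite set of simple types they obtained the asymptotically optimal condition $\sum\mu\le d^n/n!-O(d^{n-1})$ for T-smooth existence.
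* The survey [GLS2, §5.3] records that no general asymptotically proper condition was known for $n\ge3$. I know of no later solution of this problem or of Shustin's conjecture.

Results on fat points, such as [AH] and the recent work on multipoint Seshadri constants [O], do not directly give these bounds. A fat point that determines $f$ can have length of order $\mu(f)^n$.

### New results

Put $a_n=n^2((n+1)!)^{1/n}$. The inequality of arithmetic and geometric means gives $a_n\le n^2(n+3)/2$.

**Theorem A.**

1. *Every singularity in $n$ variables satisfies $d(f)\le a_n\,\mu(f)^{1/n}$.*
2. *Let $f_1,\dots,f_r$ be singularities, $r\ge1$, and let $d\ge a_n\big(\sum\tau(f_i)\big)^{1/n}+2$. Then there is an irreducible T-smooth hypersurface of degree $d$ in $\mathbb P^n$ with exactly $r$ singular points, of types $f_1,\dots,f_r$.*

This settles both problems. The next theorem gives a much better leading constant when each singularity is small compared with $d^n$. Define
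$$c(f)=\begin{cases}\tau(f)&\text{if $f$ has type $A_k$ for some $k$},\\ (n+1)\tau(f)&\text{otherwise.}\end{cases}$$

**Theorem B.** *Let $X$ be a smooth connected projective variety of dimension $n$, let $L$ be very ample, and let $d\geq1$. Let $f_1,\dots,f_r$ be singularities, $r\ge1$, and put $\tau_{\max}=\max\tau(f_i)$. Suppose that*
$$\sum_{i=1}^r c(f_i)\ \le\ h^0(X,dL)-n2^{n+2}\,L^n\,\tau_{\max}^{1/n}\,(d+1)^{n-1}.$$
*Then $|dL|$ contains an irreducible T-smooth divisor with exactly $r$ singular points, of types $f_1,\dots,f_r$.*

T-smoothness forces $\sum\tau(f_i)\le h^0(dL)$. So whenever $\tau_{\max}=o(d^n)$, Theorem B is asymptotically optimal for $A_k$-singularities, and optimal up to the factor $n+1$ in general.

In the plane, Theorem B replaces the general coefficient $1/9$ by $1/6$ in this range, and $\mu$ by $\tau$. On any threefold, it determines up to $O(d^2)$ the maximal number of nodes of a T-smooth surface in $|dL|$, a question raised in [CG].

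I do not claim that $a_n$ or the factor $n+1$ is best possible. For $n=2$ the constants in [S] are better than those of Theorem A. For fixed types $D_k,E_k$ in $\mathbb P^n$, the leading constant in [SW] is better than that of Theorem B.

Both theorems use the following interpolation result. Write $P_s$ for the space of polynomials of degree at most $s$ on $\mathbb C^n$.

**Theorem C.** *Let $Z$ be a finite scheme of length $\ell\ge1$ that can be embedded in $\mathbb C^n$. Put $s=n^2\lfloor(n!\,\ell)^{1/n}\rfloor$. Then $Z$ has an embedding in $\mathbb C^n$ for which $P_{s-1}\to\mathcal O_Z$ is onto.*

Shustin proved a bound of this order for $n=2$ using Castelnuovo functions, and noted the lack of such a theory for $n\ge3$.

### Method

Galati and Knutsen [GK], building on [CH], construct curves with $A_k$-singularities on K3 surfaces from a point of high contact with the double curve of a degeneration. After rescaling at that point, the curve becomes
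$$\nu(\xi)+\eta+\eta^{-1}=0,$$
where $\nu$ is a polynomial. Riemann's existence theorem solves the problem in this model, and versality carries the solution back to the surface.

We use this procedure for the $A_k$-singularities in Theorem B: find sections with high contact, rescale to a polynomial model, and transfer an open property back. In §3 a similar rescaling transfers only a rank, which combines with a maximality argument to give Theorem C. In §5 we place many copies of the Galati–Knutsen model, in any dimension, inside an arbitrary linear system. The copies are separated by convex weights as in Viro's patchworking [V].

## 2. Preliminaries

### Versality and models

Fix singularities $g_1,\dots,g_a$. Choose $\kappa$ so large that each $g_j$ is $\kappa$-determined and $\mathfrak m^{\kappa+1}\subset(g_j)+\mathfrak mJ(g_j)$. The $\kappa$-jets of germs of type $g_j$ form an orbit $\Sigma_j\subset\mathcal O/\mathfrak m^{\kappa+1}$ of the contact group. This orbit is a locally closed submanifold, and its tangent space at the jet of $g$ is $((g)+\mathfrak mJ(g))/\mathfrak m^{\kappa+1}$; see [GLS3, §I.2].

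Let $V$ be a finite-dimensional space of sections. For points $q_j$ varying in disjoint trivialized coordinate charts, put
$$\Phi(F,q_1,\dots,q_a)=(j^\kappa_{q_j}F)_j,\qquad M=\Phi^{-1}\Big(\prod\Sigma_j\Big).$$
Thus $(F,q)\in M$ means that $F$ has type $g_j$ at $q_j$ for every $j$. The derivative of $\Phi$ sends $(\dot F,\dot q)$ to the jets of $\dot F+\dot q_j\cdot\nabla F$. This gives the following fact.

**(∗)** *The map $\Phi$ is transverse to $\prod\Sigma_j$ at $(F,q)\in M$ if and only if $V$ is versal at the points $q_j$. In that case $M$ is smooth at $(F,q)$, and its tangent space projects onto $\ker(V\to\mathcal O_T)$.*

**Definition.** Let $V$ be a finite-dimensional space of sections on a complex $n$-manifold $U$. Let $W$ be a finite-dimensional space of holomorphic functions on a possibly disconnected $n$-manifold $\Omega$. We call $W$ a *model* of $V$ if, for each relatively compact open $\Omega'\subset\Omega$ and all small $t>0$, there are

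* open embeddings $\varphi_t:\Omega'\to U$, with trivializations of the pulled-back bundle, and
* linear maps $W\to V$, $w\mapsto w_t$,

such that $\varphi_t^*w_t\to w$ uniformly on $\Omega'$ as $t\to0$, for every $w\in W$.

**Lemma 1.** *Let $W$ be a model of $V$.*

1. *For each embedding of a finite scheme $Z$ in $\Omega$, there is an embedding in $U$ with $\operatorname{rank}(V\to\mathcal O_Z)\ge\operatorname{rank}(W\to\mathcal O_Z)$.*
2. *If some element of $W$ has singular points of types $g_1,\dots,g_a$ at which $W$ is versal, then the same holds for $V$.*

*Proof.* Uniform convergence of holomorphic functions implies locally uniform convergence of their derivatives. For (1), compose the embedding with $\varphi_t$ and use lower semicontinuity of rank.

For (2), the maps $(w,q)\mapsto(j^\kappa_{q_j}\varphi_t^*w_t)_j$ converge locally in $C^1$ to the map $\Phi$ of $W$. A transverse intersection with $\prod\Sigma_j$ therefore persists for small $t$. Apply (∗). ∎

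### Raising the degree

**Lemma 2.** *Let $L$ be very ample on $X$, let $S\subset X$ be a finite scheme, and let $d>\delta\ge0$. Suppose $H^0(\delta L)\to\mathcal O_S$ is onto. Then $H^0(dL)\to\mathcal O_X/\mathfrak m_q\mathcal I_S$ is onto for every $q\in X$. In particular, $\mathcal I_S(dL)$ is globally generated.*

*Proof.* Let $B$ be the finite algebra $\mathcal O_X/\mathfrak m_q\mathcal I_S$. Choose a basis $x_0,\dots,x_N$ of $H^0(L)$ such that $x_0$ is invertible on $\operatorname{Spec}B$ and the other $x_j$ vanish at $q$. Trivialize $L$ by $x_0$.

Let $\bar V\subset B$ be the image of $H^0(\delta L)$, and let $K=\ker(B\to\mathcal O_S)$. Then $B=\bar V+K$. The elements $x_1,\dots,x_N$ generate $\mathfrak m_qB$ and annihilate $K$. Hence $\mathfrak m_qB=\sum_{j\ge1}x_j\bar V$. Since $1\in\bar V$, we get $B=\sum_{j\ge0}x_j\bar V$. ∎

### Finite schemes that determine a singularity

Write $J=J(f)$ and $I(f)=(f)+J^2$. The module $J/J^2$ has $n$ generators over $\mathcal O/J$. Likewise $((f)+J)/I(f)$ has $n$ generators over $\mathcal O/((f)+J)$. Therefore
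$$\dim\mathcal O/J^2\le(n+1)\mu(f),\qquad\dim\mathcal O/I(f)\le(n+1)\tau(f).\tag{1}$$

Both ideals lie in $\mathfrak m^2$. If $I\subset\mathfrak m^2$ has finite colength, any embedding of $\operatorname{Spec}\mathcal O/I$ in an $n$-manifold $X$ has ideal $I$ in suitable local coordinates. Indeed, a lift $\mathcal O_{X,p}\to\mathcal O$ of the given surjection is bijective on cotangent spaces, so it is an isomorphism.

The next lemma is a form of Tougeron's lemma [T].

**Lemma 3.**

1. *Every element of $f+\mathfrak mJ^2$ is right equivalent to $f$.*
2. *There is a dense Zariski open subset of $I(f)/\mathfrak mI(f)$ such that every $g\in I(f)$ with class in this subset has the type of $f$.*

*Proof.* Let $H$ be the Hessian of $f$ at $0$. Let $h$ be a symmetric matrix over $\mathcal O$ with $\det(1+2Hh(0))\ne0$, and put $\rho=\nabla f^{\,T}h\nabla f$. We claim that $f+\rho$ is right equivalent to $f$.

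Differentiation gives $\nabla\rho=N\nabla f$ for a matrix $N$ over $\mathcal O$ with $N(0)=2Hh(0)$. So $f_t=f+t\rho$ satisfies $\nabla f_t=(1+tN)\nabla f$. The set $\{t\in\mathbb C:\det(1+tN(0))\ne0\}$ is connected and contains $0$ and $1$. On this set,
$$\partial_tf_t=\nabla f^{\,T}h\,(1+tN)^{-1}\nabla f_t.$$
The right side is the derivative of $f_t$ along a holomorphic vector field vanishing at the origin. Integrating the opposite field shows that the right equivalence class of $f_t$ is locally constant. This proves the claim, and (1) is the case $h(0)=0$.

For (2), consider the linear surjection
$$\mathbb C\times\operatorname{Sym}_n(\mathbb C)\to I(f)/\mathfrak mI(f),\qquad(u,h)\mapsto uf+\nabla f^{\,T}h\nabla f.$$
Take the image of the open set where $u\neq0$ and $\det(u\cdot1+2Hh)\ne0$. A germ with class in this image is $\tilde uf+\nabla f^{\,T}\tilde h\nabla f$, with $(\tilde u(0),\tilde h(0))$ in that open set. Divide by $\tilde u$ and apply the claim. ∎

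## 3. Interpolation and Shustin's conjecture

**Lemma 4.** *Let $R\ge1$ and $s=n^2R$. With $x=(x_1,\dots,x_{n-1})$, the space*
$$W=\operatorname{span}\{x^\beta y^j:\ |\beta|\le s,\ 0\le j<R\}$$
*is a model of $P_{s-1}$.*

*Proof.* In coordinates $(x,z)$ on $\mathbb C^n$, put
$$u_i=z-\sum_{k=1}^{i-1}x_k^{k+1}\qquad(1\le i\le n).$$
Then $\deg u_i=i$. For $i<n$, the restriction of $u_i$ to the hypersurface $u_n=0$ vanishes to order $i+1$ at the origin. Rescale at this point of contact by
$$\varphi_t(x,y)=\Big(tx,\ t^{n+1}y+\sum_{k=1}^{n-1}(tx_k)^{k+1}\Big).$$
As $t\to0$,
$$t^{-1}\varphi_t^*x_i=x_i,\qquad t^{-(i+1)}\varphi_t^*u_i\to x_i^{i+1}\quad(i<n),\qquad t^{-(n+1)}\varphi_t^*u_n=y.$$

Given $x^\beta y^j\in W$, write $\beta_i=(i+1)q_i+r_i$ with $0\le r_i\le i$. Then $x^\beta y^j$ is the limit of scalar multiples of the pullbacks of
$$u_n^j\prod_{i<n}x_i^{r_i}u_i^{q_i}.$$
Since $q_i\ge\beta_i/n-1$, this polynomial has degree
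$$|\beta|-\sum q_i+nj\ \le\ \Big(1-\frac1n\Big)s+(n-1)+n(R-1)=s-1.\qquad∎$$

**Proof of Theorem C.** Let $R=\lfloor(n!\,\ell)^{1/n}\rfloor$, so that $s=n^2R$. Among all embeddings $\iota:Z\to\mathbb C^n$, choose one that maximizes $\dim\iota^*P_{s-1}$.

We have $\dim P_R\ge(R+1)^n/n!>\ell$. So a nonzero polynomial $Q$, of some degree $R'$ with $1\le R'\le R$, vanishes on the scheme $\iota(Z)$. After a linear change of coordinates, $Q$ is monic of degree $R'$ in the last coordinate $y$. Division by $Q$ does not raise total degree. Hence
$$\iota^*P_s\subset\iota^*W,$$
with $W$ as in Lemma 4.

By Lemmas 4 and 1(1), there is another embedding $\iota'$ with $\dim\iota'^*P_{s-1}\ge\dim\iota^*W$. By the choice of $\iota$,
$$\dim\iota^*P_s\ \le\ \dim\iota^*W\ \le\ \dim\iota'^*P_{s-1}\ \le\ \dim\iota^*P_{s-1}.$$
Thus $\iota^*P_{s-1}=\iota^*P_s$. This subspace of $\mathcal O_Z$ contains $1$ and is stable under multiplication by every coordinate. It is therefore all of $\mathcal O_Z$. ∎

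**Proof of Theorem A(1).** Apply Theorem C to $Z=\operatorname{Spec}\mathcal O/J^2$. By (1), $s\le a_n\mu(f)^{1/n}$. Choose local coordinates at the image point in which $Z$ has ideal $J^2$. By Lemma 2 on $\mathbb P^n$, the map $P_s\to\mathcal O/\mathfrak mJ^2$ is onto. Choose a polynomial mapping to the class of $f$. By Lemma 3(1), its germ at that point is right equivalent to $f$. Translate the point to the origin. ∎

## 4. Monomial models of linear systems

From now on $X$ and $L$ are as in Theorem B, and $D=L^n$. A *staircase* is a finite subset of $\mathbb N^n$ that is closed under decreasing coordinates. The next lemma uses the flag valuations of Okounkov and Lazarsfeld–Mustață [LM], together with the classical Wronskian argument.

**Lemma 5.** *Let $V\subset H^0(dL)$ be a subspace, $e\ge1$ an integer, and $S_0\subset X$ a finite set. Then $V$, restricted to $X\setminus S_0$, has a model on $\mathbb C^{n-1}\times\mathbb C$ of the form*
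$$W_E=\operatorname{span}\{y^\alpha x^j:(\alpha,j)\in E\}.$$
*Here $E$ is a staircase with $\dim V$ elements, all satisfying*
$$|\alpha|\le d/e,\qquad j\le Dde^{n-1}.\tag{2}$$

*Proof.* Choose general $s_0,\dots,s_{n-1}\in H^0(eL)$. By Bertini's theorem, for small $b\in\mathbb C^{n-1}$ and $i\le n-1$, the scheme
$$Y_i(b)=\{s_1-b_1s_0=\dots=s_i-b_is_0=0\}$$
is smooth and connected of dimension $n-i$. Near a general point of $Y_{n-1}(0)$, extend the functions $y_i=s_i/s_0$ to coordinates $(y,x)$ on a small polydisc $\Delta\subset X\setminus S_0$. Trivialize $L$ there.

For $p\in\Delta$, let $E(p)$ be the set of lexicographically smallest Taylor exponents at $p$ of nonzero elements of $V$. Gaussian elimination gives $|E(p)|=\dim V$.

*The bounds.* Let $F$ have smallest exponent $(\alpha,j)$ at $p$, and put $b=y(p)$. Divide $F$ by $(s_1-b_1s_0)^{\alpha_1}$, restrict to $Y_1(b)$, and continue down the flag. This produces a nonzero section of $(d-e|\alpha|)L$ on the curve $Y_{n-1}(b)$ that vanishes to order $j$ at $p$. Hence $0\le j\le(d-e|\alpha|)e^{n-1}D$, which gives (2).

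*The staircase property.* Let $F_1,\dots,F_N$ be a basis of $V$, and put $v_\gamma=(\partial^\gamma F_1,\dots,\partial^\gamma F_N)$. Then $\gamma\in E(p)$ exactly when $v_\gamma(p)$ is not a linear combination of the vectors $v_{\gamma'}(p)$ with $\gamma'<\gamma$.

Define $E$ by the same condition over the field of meromorphic functions on $\Delta$. Then $|E|\le N$. Differentiating a linear relation shows that the complement of $E$ is closed under increasing coordinates. So $E$ is a staircase.

Choose one relation for each $\gamma\notin E$, and choose $p$ outside the poles of these countably many relations. Then $E(p)\subset E$, and so $E(p)=E$.

*The limit.* Center the coordinates at $p$ and call them $z_1,\dots,z_n$. For $\gamma\in E$, choose $F_\gamma\in V$ with lexicographically smallest term $z^\gamma$. Take an integer $K>\max_{\gamma\in E}|\gamma|$ and weights $w_i=K^{n-i}$. Then $w\cdot\gamma'>w\cdot\gamma$ whenever $\gamma\in E$ and $\gamma'>\gamma$. Hence
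$$t^{-w\cdot\gamma}F_\gamma(t^{w_1}z_1,\dots,t^{w_n}z_n)\to z^\gamma$$
uniformly on compact sets. ∎

Put $\Lambda_d=D(d+1)^{n-1}$. For $e=1$, the staircase lies in the box $[0,d]^{n-1}\times[0,Dd]$. Each *slice* of this box, obtained by fixing one coordinate, has at most $\Lambda_d$ lattice points. Sections with $\alpha_1\ge3$ are divisible by $(s_1-b_1s_0)^3$. Consequently
$$h^0(dL)\le(d+1)\Lambda_d,\qquad h^0((d-3)L)\ge h^0(dL)-3\Lambda_d.\tag{3}$$

**Proposition 6.** *Let $Z=Z_1\sqcup\dots\sqcup Z_r$, where each $Z_i$ embeds in $\mathbb C^n$ and has length at most $\ell$. Put $s=n^2\lfloor(n!\,\ell)^{1/n}\rfloor$. If*
$$\operatorname{length}Z\le h^0(dL)-s\Lambda_d,$$
*then $Z$ has an embedding in $X$ for which $H^0(dL)\to\mathcal O_Z$ is onto.*

*Proof.* Suppose $Z_1,\dots,Z_{i-1}$ have been embedded and impose independent conditions. The space $V$ of sections vanishing on them has dimension at least $s\Lambda_d$. Apply Lemma 5 to $V$, with $e=1$ and $S_0$ their support.

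If $\gamma\notin E$, every point of $E$ has some coordinate smaller than the corresponding coordinate of $\gamma$. So $E$ is covered by $|\gamma|$ slices, which forces $|\gamma|\ge s$. Thus $P_{s-1}\subset W_E$.

By Theorem C and Lemma 1(1), we can embed $Z_i$ in $X\setminus S_0$ so that $V\to\mathcal O_{Z_i}$ is onto. Continue by induction. ∎

## 5. Tacnode models in an arbitrary linear system

The following lemma is the existence statement underlying [GK, §3]. We include a short proof.

**Lemma 7.** *Let $k_1,\dots,k_r$ be positive integers, let $m=1+\sum k_i$, and let $v\in\mathbb C^*$. There is a monic polynomial $\nu$ of degree $m$ such that $\nu'$ has distinct zeros of multiplicities $k_1,\dots,k_r$ and all critical values of $\nu$ lie in $\{v,-v\}$.*

*Proof.* Put $l_0=1$ and $l_i=l_{i-1}+k_i$. Let $\sigma_i\in\mathfrak S_m$ be the cycle $(l_{i-1},l_{i-1}+1,\dots,l_i)$. The cycles with odd index are disjoint, as are those with even index. Let $\sigma_+$ and $\sigma_-$ be their respective products.

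The permutation $\sigma_+\sigma_-$ is a product of the transpositions $(j,j+1)$, each used once. Each successive factor joins two different cycles, so the product is an $m$-cycle.

Riemann's existence theorem gives a connected cover of $\mathbb P^1$ with monodromy $\sigma_+,\sigma_-,(\sigma_+\sigma_-)^{-1}$ over $v,-v,\infty$. Its total ramification is $2m-2$, so it has genus zero. It is totally ramified over $\infty$, so it is given by a polynomial. Rescaling the variable makes this polynomial monic. ∎

**Proposition 8.** *Let $V\subset H^0(dL)$ be any subspace, let $S_0\subset X$ be finite, and let $e$ be an integer with $1\le e\le d$. Suppose that $1\le k_i\le e^n$ for $i=1,\dots,a$, and that*
$$\sum k_i\le\dim V-n2^nDe\,d^{n-1}.$$
*Then some $F\in V$ has singular points of types $A_{k_1},\dots,A_{k_a}$ outside $S_0$ at which $V$ is versal.*

The section $F$ may have further singularities. We remove them in §6.

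*Proof.* By Lemmas 5 and 1(2), it suffices to find such an element of $W_E$.

**Step 1: distributing the singularities.** Let $A\subset\mathbb N^{n-1}$ be the projection of $E$. For $\alpha\in A$, let $h_\alpha$ be the number of points of $E$ above $\alpha$. Then $W_E$ contains $p(x)y^\alpha$ for every polynomial $p$ of degree less than $h_\alpha$.

Let $\epsilon_1,\dots,\epsilon_{n-1}$ be the unit vectors, and put
$$A^\circ=\{\alpha\in A:\ \alpha\pm\epsilon_i\in A\text{ for all }i\}.$$
By (2), each coordinate takes at most $2d/e$ values on $A$, and $h_\alpha\le2Dde^{n-1}$. Each line in a coordinate direction meets $A$ in an interval, which has at most two endpoints. So $|A\setminus A^\circ|\le2(n-1)(2d/e)^{n-2}$, and
$$\sum_{\alpha\in A^\circ}h_\alpha\ge\dim V-(n-1)2^nDe\,d^{n-1}.$$

Assign the numbers $k_i$ one at a time to elements $\alpha\in A^\circ$, so that the total assigned to any element used stays at most $h_\alpha-2$. Suppose some $k_i$ cannot be assigned. Then every $\alpha\in A^\circ$ already carries at least $h_\alpha-1-k_i\ge h_\alpha-2e^n$. Since $|A^\circ|\le(2d/e)^{n-1}$, the total already assigned is at least $\dim V-n2^nDe\,d^{n-1}$. This contradicts the hypothesis, as $k_i$ is still unassigned.

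Let $B\subset A^\circ$ be the set of elements used. For $\alpha\in B$, let $m_\alpha-1$ be the total assigned to $\alpha$. Then $2\le m_\alpha<h_\alpha$. Put $m_\alpha=0$ for $\alpha\in A\setminus B$.

**Step 2: the local models.** Choose distinct numbers $x_\alpha\in\mathbb C$ for $\alpha\in A$. For $\alpha\in B$, put
$$g_\alpha(\eta)=\sum_{i=1}^{n-1}\big(b^+_{\alpha i}\eta_i+b^-_{\alpha i}\eta_i^{-1}\big),\qquad b^\pm_{\alpha i}=(x_\alpha-x_{\alpha\pm\epsilon_i})^{m_{\alpha\pm\epsilon_i}}\ne0.$$
The critical points of $g_\alpha$ on $(\mathbb C^*)^{n-1}$ are nondegenerate. Its critical values are the sums $\sum_i\pm2\sqrt{b^+_{\alpha i}b^-_{\alpha i}}$, and at least one of them, $v_\alpha$, is nonzero. Since $g_\alpha$ is odd, $-v_\alpha$ is also a critical value.

Apply Lemma 7 to $v_\alpha$ and the numbers assigned to $\alpha$. This gives a monic polynomial $\nu_\alpha$ of degree $m_\alpha$. On $\Omega_\alpha=(\mathbb C^*)^{n-1}\times\mathbb C$, put
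$$G_\alpha(\eta,\xi)=g_\alpha(\eta)+\nu_\alpha(\xi).$$

Let $\xi_0$ be a zero of $\nu'_\alpha$ of multiplicity $k$. Choose a critical point $\eta_0$ of $g_\alpha$ with value $-\nu_\alpha(\xi_0)$. Then $G_\alpha$ has type $A_k$ at $(\eta_0,\xi_0)$, with Tjurina algebra $\mathbb C[\xi]/(\xi-\xi_0)^k$. The direct sum of these algebras over the zeros $\xi_0$ is $\mathbb C[\xi]/(\nu_\alpha')$. It is spanned by $1,\xi,\dots,\xi^{m_\alpha-2}$.

Let $\Omega=\bigsqcup_{\alpha\in B}\Omega_\alpha$, and let $G$ be the function equal to $G_\alpha$ on each $\Omega_\alpha$. For $0\le j\le m_\alpha-2$, let $H_{\alpha j}$ equal $\xi^j$ on $\Omega_\alpha$ and $0$ elsewhere. Let $W$ be the space with basis $G$ and all the $H_{\alpha j}$. Then $G$ has the required singular points, and $W$ is versal at them. By Lemma 1(2), it remains to show that $W$ is a model of $W_E$.

**Step 3: the degeneration.** Write $\|\alpha\|^2=\sum\alpha_i^2$. Put $p_{\alpha,t}=1$ for $\alpha\in A\setminus B$, and
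$$p_{\alpha,t}(x)=t\,\nu_\alpha\big(t^{-1/m_\alpha}(x-x_\alpha)\big)\qquad(\alpha\in B).$$
In both cases $p_{\alpha,t}\to(x-x_\alpha)^{m_\alpha}$ coefficientwise as $t\to0$. Define elements of $W_E$ by
$$G_t=\sum_{\beta\in A}t^{\|\beta\|^2}p_{\beta,t}(x)\,y^\beta,\qquad H_{\beta j,t}=t^{\|\beta\|^2+1-j/m_\beta}(x-x_\beta)^jy^\beta.$$

On $\Omega_\alpha$, define $\varphi_t$ by
$$y_i=t^{-2\alpha_i}\eta_i,\qquad x=x_\alpha+t^{1/m_\alpha}\xi,$$
and trivialize by multiplying pullbacks by $t^{\|\alpha\|^2-1}\eta^{-\alpha}$. Since the $x_\alpha$ are distinct, $\varphi_t$ embeds any relatively compact open subset of $\Omega$ when $t$ is small.

On $\Omega_\alpha$, the term $t^{\|\beta\|^2}y^\beta$ becomes $t^{\|\beta-\alpha\|^2-1}\eta^{\beta-\alpha}$. So $G_t$ becomes
$$\nu_\alpha(\xi)+\sum_{\beta\ne\alpha}t^{\|\beta-\alpha\|^2-1}\,p_{\beta,t}(x_\alpha+t^{1/m_\alpha}\xi)\,\eta^{\beta-\alpha}.$$
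In the sum, only the terms $\beta=\alpha\pm\epsilon_i$ survive as $t\to0$. The limit is $G_\alpha$.

Similarly, $H_{\alpha j,t}$ becomes exactly $\xi^j$ on $\Omega_\alpha$. For $\beta\ne\alpha$, the function $H_{\beta j,t}$ becomes $O(t^{\|\beta-\alpha\|^2-j/m_\beta})$ there. This tends to zero because $j<m_\beta$. Hence $W$ is a model of $W_E$. ∎

## 6. The global existence theorems

**Lemma 9.** *Let $Z\subset X$ be a finite scheme supported at points $p_i$, with ideal $I(f_i)$ in suitable coordinates at $p_i$. Suppose that $\delta\ge0$ and that $H^0(\delta L)\to\mathcal O_Z$ is onto. Suppose also that some $F\in V=H^0(\mathcal I_Z(\delta L))$ has singular points $q_1,\dots,q_a\notin Z$, of types $g_1,\dots,g_a$, at which $V$ is versal. We allow $a=0$ or $Z=\emptyset$.*

*Then for every $d\ge\delta+3$, the system $|dL|$ contains an irreducible T-smooth divisor whose singularities are exactly the $f_i$ and the $g_j$.*

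*Proof.* Let $T$ be the Tjurina scheme of $F$ at the points $q_j$. The hypotheses say that $H^0(\delta L)\to\mathcal O_{Z\cup T}$ is onto. Multiply $F$ by a section of $(d-\delta)L$ that vanishes nowhere on $Z\cup T$, and call the product $F_0$. Then $H^0(\mathcal I_Z(dL))$ is versal at the singular points $q_j$ of $F_0$. Let $M$ be a small neighbourhood of $(F_0,q)$ in the manifold given by (∗) for this space.

For $(G,q')\in M$, let $S$ be the union of $Z$ and the Tjurina scheme of $G$ at the points $q'_j$. Each of these Tjurina algebras is a quotient of $\mathcal O/\mathfrak m^{\kappa+1}$ by the span of finitely many vectors that vary holomorphically with $(G,q')$. So surjectivity of $H^0(\delta L)\to\mathcal O_S$ is an open rank condition, and we may assume it holds throughout $M$.

At every point of $M$ we now know two things. By (∗), the tangent space projects onto $H^0(\mathcal I_S(dL))$. By Lemma 2, this space generates $\mathcal I_S(dL)$.

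*The types at the $p_i$.* It follows that each map $M\to I(f_i)/\mathfrak mI(f_i)$ is a submersion. By Lemma 3(2), after replacing $M$ by a dense open subset, every $G$ has type $f_i$ at $p_i$ for all $i$.

*No other singularities.* Consider the triples $(G,q',z)\in M\times X$ with $z$ different from all $p_i$ and $q'_j$. By global generation, at each zero of $G(z)$ its derivative in some direction tangent to $M$ is nonzero. So these zeros form a manifold. By Sard's theorem, its projection to $M$ has a regular value $(G,q')$. The divisor $C=\{G=0\}$ is then smooth away from the $p_i$ and $q'_j$.

*T-smoothness.* At $p_i$ we have $G\in(f_i)+J(f_i)^2$, so $(G)+J(G)\subset(f_i)+J(f_i)$. These two ideals have the same colength, so they are equal, and they contain $I(f_i)$. Thus the whole Tjurina scheme of $C$ lies in $S$, and $C$ is T-smooth.

*Irreducibility.* The divisor $C$ is reduced because its singularities are isolated, and connected because it is ample. If $n\ge3$, two intersecting components would give a singular locus of positive dimension. So $C$ is irreducible.

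Let $n=2$, and suppose $C=C_1+C_2$ with $C_1,C_2$ nonzero and effective. By the product rule, the scheme $Y=C_1\cap C_2$ lies in the Tjurina scheme of $C$, hence in $S$. Kodaira vanishing and Castelnuovo–Mumford regularity show that $K_X+(d-\delta)L$ is globally generated. Therefore $H^0(K_X+C)\to\mathcal O_Y$ is onto. Since $H^1(K_X+C)=0$, we get $H^1(\mathcal I_Y(K_X+C))=0$.

The Koszul sequence
$$0\to\mathcal O_X(K_X)\to\mathcal O_X(K_X+C_1)\oplus\mathcal O_X(K_X+C_2)\to\mathcal I_Y(K_X+C)\to0$$
now embeds $H^2(K_X)=\mathbb C$ in $\bigoplus_iH^2(K_X+C_i)$. The latter is zero by Serre duality, a contradiction. ∎

**Proof of Theorem A(2).** Let $Z=\bigsqcup_i\operatorname{Spec}\mathcal O/I(f_i)$. By (1), its length is at most $(n+1)\sum\tau(f_i)$. Theorem C embeds $Z$ in $\mathbb P^n$ so that it imposes independent conditions in degree $s-1$, where $s\le a_n(\sum\tau(f_i))^{1/n}$. Apply Lemma 9 with $\delta=s-1$ and $a=0$. ∎

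**Proof of Theorem B.** Put $\theta=\tau_{\max}^{1/n}\ge1$, $e=\lceil\theta\rceil\le2\theta$, and $\delta=d-3$. The hypothesis and the first inequality in (3) give $d+1>32\theta$, so $e\le\delta$. The second inequality in (3) gives
$$\sum c(f_i)\le h^0(\delta L)-n2^{n+1}\theta\Lambda_d.\tag{4}$$

Let $Z$ be the disjoint union of the schemes $\operatorname{Spec}\mathcal O/I(f_i)$ for those $f_i$ that are not of any type $A_k$. By (1), each has length at most $c(f_i)\le(n+1)\tau_{\max}$. With $\ell=(n+1)\tau_{\max}$, the number $s$ in Proposition 6 satisfies
$$s\le a_n\theta\le n2^{n+1}\theta.$$
By (4) and Proposition 6, we can embed $Z$ in $X$ so that $H^0(\delta L)\to\mathcal O_Z$ is onto.

Put $V=H^0(\mathcal I_Z(\delta L))$, and let $A_{k_1},\dots,A_{k_a}$ be the remaining singularities. Then $k_j\le e^n$, and (4) gives
$$\sum k_j\le\dim V-n2^{n+1}\theta\Lambda_d\le\dim V-n2^nDe\,\delta^{n-1}.$$
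If $a>0$, Proposition 8 in degree $\delta$ gives an element of $V$ with these singularities away from $Z$, at which $V$ is versal. Lemma 9 completes the proof. ∎

## References

[AH] J. Alexander, A. Hirschowitz, *An asymptotic vanishing theorem for generic unions of multiple points*, Invent. Math. 140 (2000), 303–325.

[CG] C. Ciliberto, C. Galati, *Limits of nodal surfaces and applications*, arXiv:2406.12365.

[CH] L. Caporaso, J. Harris, *Parameter spaces for curves on surfaces and enumeration of rational curves*, Compositio Math. 113 (1998).

[GK] C. Galati, A. L. Knutsen, *On the existence of curves with $A_k$-singularities on K3 surfaces*, arXiv:1107.4568.

[GLS1] G.-M. Greuel, C. Lossen, E. Shustin, *Plane curves of minimal degree with prescribed singularities*, Invent. Math. 133 (1998), 539–580.

[GLS2] G.-M. Greuel, C. Lossen, E. Shustin, *Equisingular families of projective curves*, arXiv:math/0612310.

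[GLS3] G.-M. Greuel, C. Lossen, E. Shustin, *Introduction to Singularities and Deformations*, Springer, 2007.

[KT] T. Keilen, I. Tyomkin, *Existence of curves with prescribed topological singularities*, Trans. Amer. Math. Soc. 354 (2002), 1837–1860.

[LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[O] OpenAI, *Maximal multipoint Seshadri constants in higher dimensions*, preprint, October 2026.

[S] E. Shustin, *Analytic order of singular and critical points*, Trans. Amer. Math. Soc. 356 (2004), 953–985; arXiv:math/0209043.

[SW] E. Shustin, E. Westenberger, *Projective hypersurfaces with many singularities of prescribed types*, J. London Math. Soc. 70 (2004).

[T] J.-C. Tougeron, *Idéaux de fonctions différentiables I*, Ann. Inst. Fourier 18 (1968).

[V] O. Viro, *Patchworking real algebraic varieties*, arXiv:math/0611382.
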